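\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,latexsym,amssymb}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\ox}{\otimes}
\newcommand{\fin}{\hfill $\Box$ \medskip}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{remark}[proposition]{Remark}

\begin{document}

\centerline{\Large\bf HOLOMORPHIC LOCAL MODELS FOR LINEAR}
\bigskip
\centerline{\Large\bf SYSTEMS ON SYMPLECTIC MANIFOLDS}

\vskip 1.5cm
\begin{center}
Claude\\
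Autonomous unpublished manuscript
\end{center}

\centerline{\sc Abstract}
{\small Auroux conjectured that approximately holomorphic theory gives, on every
closed integral symplectic $2n$-manifold and for every $m$, maps to $\CP^m$
which are locally modelled on generic holomorphic maps. We disprove the
conjecture and locate its range of validity. For $n\geq 18$ it is true
when $m\leq 11$ and false when $13\leq m\leq n$.}

\vskip 1cm

\section{Introduction.} \label{introduction}
Since Donaldson's paper \cite{Do96}, approximately holomorphic sections have
played the role of linear systems on a closed symplectic manifold
$(X^{2n},\omega)$. A choice of $m+1$ sections defines a map to $\CP^m$ away from
a base locus. For $m=1$ this gives Lefschetz pencils \cite{Do99}. For $m=2$ it
gives maps with folds and cusps, which are branched coverings when $n=2$
\cite{Au00,Au01a}. These maps yield topological information because they become
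{\it exactly} holomorphic in suitable approximately holomorphic coordinates
around each point.

In the introduction of \cite{Au01a}, Auroux predicted that the same happens in
all dimensions of source and target, the local models being those of generic
holomorphic maps. He proved the necessary transversality for jets in
\cite{Au01b}. What remained was to remove the antiholomorphic part of the map
along its singularities. Gompf expresses a similar expectation for $m=n-1$ in the
introduction of \cite{Go04}. As far as we know, the published constructions with
$m\leq n$ stop at $m=2$.

We assume $1\leq m\leq n$ throughout, and we write $H(n,m)$ for Auroux's
conjecture in these dimensions. Its precise form is Definition \ref{conj}. We prove
\begin{theorem} \label{main_thm}
For $n\geq 18$, the statement $H(n,m)$ is true if $m\leq 11$ and false if
$m\geq 13$. More generally, for arbitrary $n$:
\begin{enumerate}
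\item $H(n,m)$ is true if $m\leq 11$ and $n\geq 2m-4$. It is also true in
Mather's nice dimensions, which include all pairs with $m\leq 5$.
\item $H(n,m)$ is false if $13\leq m\leq n-3$, if $m=n-2\geq 15$, if
$m=n-1\geq 13$, if $m=n\geq 18$, and if $(n,m)=(12,9)$. In these cases there is a
symplectic nilmanifold on which no linear system, of any degree, has the required models.
\item For $(n,m)=(12,9)$, $(14,13)$ and $(18,18)$ the counterexample persists if the
coordinates are only required to be of class $C^1$ and tamed by the symplectic forms.
\end{enumerate}
\end{theorem}
For $m\leq 2$ the antiholomorphic part is removed by hand, one stratum at a time.
This is impractical when the strata are many and singular. We use instead a complexification, one step of which resembles an argument of
Presas \cite{Pr00}. Near a contact boundary, he replaces a perturbation which is
merely smooth in the Reeb variable by a holomorphic function of the complexified
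variable. The bounds away from the real locus may be large, but they do not depend on
the power $k$ of the line bundle, and this is all that is needed. We make a similar
replacement in all the real variables of $X$ at once. The fibres of the map can then be
pushed to honest complex subvarieties of a complexification of $X$. After
complexifying the variables of the target as well, the antiholomorphic part becomes a
parameter in a holomorphic unfolding, and at a stable singularity it is absorbed
by a change of coordinates.

The obstruction comes from the moduli of singularities. A modulus is a holomorphic
function in every local model. Hence a stratum of complex dimension $2$ along which two
moduli vary is forced to be an algebraic surface. We show that such strata cannot be
avoided in high dimensions, and that some symplectic manifolds cannot contain them.

Several tools are borrowed. The language of limit sections is Mohsen's
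\cite{Mo16}. Integrable structures depending on a parameter were used by Voisin
\cite{Vo00}, and complexifications of almost-complex manifolds by Demailly and
Gaussier \cite{DG17}. The averaging of complex structures in Subsection \ref{nonempty}
follows Gompf \cite{Go04}. The nilmanifolds are those of Babenko and Taimanov \cite{BT00}.

Section \ref{defini} contains the definitions and reduces Theorem \ref{main_thm} to two
criteria on jet spaces. The criterion for existence is proved in Section \ref{models},
and the criterion for non-existence in Section \ref{topol}.

\section{Definitions and results.} \label{defini}
We first fix the meaning of the words ``generic'' and ``local model''. Then we state the
two criteria and deduce Theorem \ref{main_thm} from them. Dimensions of varieties are complex.

\subsection{Generic germs.} \label{germs}
Let $\cJ^r$ be the space of $r$-jets of holomorphic germs $(\C^n,0)\to(\C^m,0)$. The
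connected algebraic group $\cA^r$ of $r$-jets of coordinate changes in source and target acts
on it, and ``invariant'' refers to this action. For a holomorphic map $F$, let
$j^rF(z)$ be the jet of $F(z+\cdot)-F(z)$. For $W\subset\cJ^r$ put
$$W(F)=\{z: j^rF(z)\in W\}.$$
We say that $F$ avoids $W$ if $W(F)$ is empty. The jets of submersions form a single dense
orbit, so every proper closed invariant set consists of critical jets.

\begin{definition}
A negligible set is a closed invariant algebraic subset of some $\cJ^r$ of
codimension greater than $n$.
\end{definition}
A generic holomorphic map avoids any given negligible set. A finite union of
negligible sets, pulled back to a common order, is negligible. Transversality to invariant
strata, for instance those of Boardman, is a condition of this kind, by the next lemma.
We prove it in Subsection \ref{nonempty}, which does not depend on Section \ref{models}.

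\begin{lemma} \label{thom}
Let $Z\subset\cJ^r$ be a non-empty smooth locally closed invariant subvariety of
positive codimension.
\begin{enumerate}
\item The $(r+1)$-jets of the germs $F$ such that $j^rF$ meets $Z$ non-transversely
at $0$ lie in a negligible set.
\item If $Z$ has codimension $n$, there is a germ $F$ such that $j^rF$ meets $Z$
transversely at $0$.
\end{enumerate}
\end{lemma}

Let $F$ be a holomorphic germ at a point $z_0$ with local ring $(\cO,\fm)$, and let
$\fm_F$ be the ideal generated by the components of $F-F(z_0)$. The germ is {\it stable}
if the constant vectors span, over $\C$, the module
$$T^1=\cO^m/(dF\cdot\cO^n+\fm_F\cO^m).$$
In that case $\dim T^1\leq m$. So $\fm^mT^1=0$, and the fibre of $F$ through $z_0$
contains no other critical point near $z_0$. By Nakayama's lemma, stability may be tested in
$T^1/\fm^{m+1}T^1$. The unstable germs therefore define a closed invariant algebraic set
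$$\cU\subset\cJ^{m+1}.$$
We use Mather's theorem in the holomorphic category (see \cite[Chapters 3 and 4]{MN20}).
It says that a stable germ has the following two properties.
\begin{enumerate}
\item[(S1)] Every element of $\cO^m$ has the form $dF\cdot\xi-\upsilon\circ F$, where $\xi$ and
$\upsilon$ are germs of holomorphic vector fields on source and target.
\item[(S2)] If $\Phi(z,p)$ is holomorphic and $\Phi(\cdot,p_0)=F$, there are holomorphic
families of local biholomorphisms $\alpha_p$, $\beta_p$, equal to the identity for $p=p_0$,
such that $\beta_p\circ\Phi(\cdot,p)=F\circ\alpha_p$.
\end{enumerate}

Suppose that the cokernel of $dF(0)$ has dimension $c$, the {\it corank}. The kernel then has
dimension $\kappa=c+n-m$. In suitable coordinates $F(t,x)=(t,q(t,x))$, where $x\in\C^\kappa$ and
$q$ vanishes to second order. The quadratic part $Q:\C^\kappa\to\C^c$ of $q(0,\cdot)$ is
the {\it intrinsic quadratic map}. It is well defined up to $GL_\kappa\times GL_c$.

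\subsection{Linear systems with local models.}
Let $(X^{2n},\omega)$ be closed and of integer class. Thus there is a hermitian line bundle
$L$ with a connection of curvature $-i\omega$. Fix a compatible almost-complex structure
$J$, with metric $g$, and put $g_k=kg$. We write $Y=\CP^m$, with its complex structure $I$
and its Fubini--Study form. For $y\in Y$, $P_y$ is the orthogonal projection of $\C^{m+1}$
onto the line $y$.

A smooth chart of $X$ with values in $\C^n$ is {\it $\epsilon$-holomorphic} if the complex
structure it induces differs from $J$ by less than $\epsilon$ in operator norm. It is {\it tame}
if that structure is tamed by $\omega$, which is automatic when $\epsilon<1$. The same words
apply to charts of $Y$.

\begin{definition} \label{def_models}
Let $s$ be a smooth section of $L^{k}\ox\C^{m+1}$, with zero set $B$, and let
$f=[s]:X-B\to Y$. We say that $s$ has $\epsilon$-holomorphic models if:
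\begin{enumerate}
\item near each point of $B$ we have $s=(z_1,\ldots,z_{m+1})$ in some
$\epsilon$-holomorphic chart and some frame of $L^k$ (so $B=\emptyset$ if $m=n$);
\item for each $x\in X-B$ there are $\epsilon$-holomorphic charts $\phi$ at $x$ and $\psi$ at
$f(x)$ such that $F=\psi\circ f\circ\phi^{-1}$ is holomorphic.
\end{enumerate}
The models avoid a set $\cB\subset\cJ^r$ if all these maps $F$ do.
\end{definition}

\begin{definition} \label{conj}
$H(n,m)$ is the following statement. For every $(X^{2n},\omega,L,J)$ as above, every
$\epsilon>0$ and every negligible set $\cB$, and for all large $k$, some section of
$L^k\ox\C^{m+1}$ has $\epsilon$-holomorphic models avoiding $\cB$.
\end{definition}

The transitions between two models are only smooth. Nevertheless the holomorphic type
of the singularity is well defined.
\begin{lemma} \label{invariance}
Let $F_a$ and $F_b$ be holomorphic models of $f$ at $x$ in tame smooth charts. Then their
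$r$-jets at $x$ lie in the same $\cA^r$-orbit, for every $r$. If the charts are tame and only
of class $C^1$, the two models have the same corank and equivalent intrinsic quadratic maps.
\end{lemma}
\noindent{\bf Proof:}
Centre the charts and let $\phi$, $\psi$ be the transitions, so that $\psi\circ F_b=F_a\circ\phi$.
In formal power series this reads
$\psi(F_b(z),\bar F_b(\bar z))=F_a(\phi(z,\bar z))$. Setting $\bar z=0$ gives
\begin{equation} \label{holpart}
\psi(F_b(z),0)=F_a(\phi(z,0)).
\end{equation}
Let $J_a$, $J_b$ be the complex structures of the two charts on $T_xX$. The linear part of
$\phi(z,0)$ corresponds to $\frac12(1-J_aJ_b)=-\frac12J_a(J_a+J_b)$. It is invertible because
$\omega(v,(J_a+J_b)v)>0$ for $v\neq0$. The same holds for $\psi(w,0)$, and the first claim follows.

In the $C^1$ case, the complex linear parts of $d\phi(0)$ and $d\psi(0)$ are still isomorphisms
which intertwine $dF_b(0)$ and $dF_a(0)$. Write both models in the form $(t,q(t,x))$ and put
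$\phi(0,x)=(t',x')$. Then $\psi(0,q_b(0,x))=(t',q_a(t',x'))$, so $t'=O(|x|^2)$. The terms of order
two give $\beta Q_b(x)=Q_a(\alpha x)$, where $\alpha$ and $\beta$ are the real linear maps induced on
kernels and cokernels. The part of type $(2,0)$ of this identity is
$\beta^{1,0}Q_b(x)=Q_a(\alpha^{1,0}x)$, and $\alpha^{1,0}$, $\beta^{1,0}$ are isomorphisms.
\fin

So a proper closed invariant algebraic set $W\subset\cJ^r$ defines a set $W(f)\subset X-B$, equal to
$W(F)$ in each model. It is compact, because $f$ is a submersion near $B$.

\subsection{The two criteria.}
\begin{theorem} \label{flexible}
If $\cU$ has codimension at least $n$, then $H(n,m)$ is true.
\end{theorem}

\begin{theorem} \label{rigid}
Let $n\geq3$. Suppose that $W\subset\cJ^r$ is a closed irreducible invariant variety of codimension
$n-2$ with two algebraically independent invariant rational functions $\lambda_1,\lambda_2$.
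Then there are a symplectic nilmanifold $X^{2n}$ of integer class, a negligible set $\cB$ and
$\epsilon>0$ with the following property. For any compatible $J$ and any $k\geq1$, no section of
$L^k\ox\C^{m+1}$ has $\epsilon$-holomorphic models avoiding $\cB$.

If $W$ is the set of $2$-jets of corank at least $c$, and the $\lambda_i$ are invariants of the
intrinsic quadratic map, the same holds for models in tame charts of class $C^1$.
\end{theorem}

\subsection{Proof of Theorem \ref{main_thm}.}
The first sentence of the theorem follows from (1) and (2).

\medskip
\noindent{\bf Proof of (1):}
We check the hypothesis of Theorem \ref{flexible}, working in $\cJ^r$ with $r$ large. In the nice
dimensions, finitely many contact orbits cover the complement of a negligible set, and a germ
is stable exactly when its jet is transverse to its contact orbit \cite{Ma71,MN20}. So $\cU$ is
negligible by Lemma \ref{thom}.

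Now let $m\leq11$ and $n\geq2m-4$. The jets of corank at least $2$ have codimension
$2(n-m+2)\geq n$. The other jets are covered by Zariski open sets on which $m-1$ of the components
of $F$, called $u$, and $n-m+1$ of the original coordinates, called $x$, form a coordinate system. There
$$F(u,x)=\Big(u,\ g_0(x)+\sum_{i=1}^{m-1}u_ig_i(x)+O(|u|^2)\Big),$$
and the coefficients of the last component are free parameters. The jet is critical when
$g_0\in\fm^2$, which imposes $n-m+1$ conditions. It is then stable exactly when
$1,g_1,\ldots,g_{m-1}$ span $\C\{x\}/(g_0,\partial g_0)$. The dimension $\tau$ of this algebra
is at most the Milnor number $\mu$ of $g_0$. For fixed $g_0$, instability therefore imposes at least
$m-\tau+1\geq m-\mu+1$ conditions on the $g_i$.

By Arnold's classification \cite[\S15]{AGV85}, the jets in $\fm^2$ outside a set of codimension at least
$10$ fall into finitely many simple or unimodal classes. A class with Milnor number $\mu$ has
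codimension $\mu-1$ or $\mu-2$ in $\fm^2$. The unstable jets coming from it have codimension at least
$$(n-m+1)+(\mu-2)+(m-\mu+1)=n.$$
The remaining jets have codimension at least $(n-m+1)+10\geq n$.
\fin

\noindent{\bf Proof of (2) and (3):}
We use two kinds of closed irreducible invariant varieties $Z$. The first is the set of $2$-jets of corank
at least $c$. It has codimension $c\kappa$. By Rosenlicht's theorem \cite{Ro56}, the number of
independent rational invariants of an action is the codimension of a general orbit. So the intrinsic
quadratic map has at least $\frac12c\kappa(\kappa+1)-(\kappa^2+c^2-1)$ of them.

The second kind exists for $n-m\geq3$. It is the closure of the set of $3$-jets of corank $1$ for which
the Hessian of $g_0$ has a kernel of dimension $4$. Its codimension is $(n-m+1)+10$. The cubic part of $g_0$
on this kernel is a form $C$, well defined up to $GL_4$, and it has at least $20-16=4$ invariants.
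We obtain the following table.
$$\begin{array}{c|c|c|c}
n-m & Z & \mbox{codimension} & \mbox{invariants, at least} \\ \hline
0 & (c,\kappa)=(4,4) & 16 & 9 \\
1 & (c,\kappa)=(3,4) & 12 & 6 \\
2 & (c,\kappa)=(3,5) & 15 & 12 \\
\geq3 & \mbox{cubic} & n-m+11 & 4 \\
3 & (c,\kappa)=(2,5) & 10 & 2
\end{array}$$
Put $d=n-\mathrm{codim}\,Z$. The pairs in (2) are those with $d\geq2$ in the first four rows, and
with $d=2$ in the last one. If $d=2$ we apply Theorem \ref{rigid} to $W=Z$. This also proves (3).

Let $d\geq3$. Choose three independent invariants $\lambda=(\lambda_1,\lambda_2,\lambda_3)$. Let
$Z^\circ\subset Z\subset\cJ^r$ be the invariant open set where $Z$ is smooth and $\lambda$ is a regular
submersion. Consider the $(r+1)$-jets of germs $F$ such that $j^rF$ meets $Z^\circ$ transversely at $0$.
Among them, let $V$ be the set where the differential at $0$ of $\lambda\circ j^rF:Z(F)\to\C^3$ is not onto.

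The set $V$ is not empty. For $Z$ of the first kind, take $Q$ general and
$$F(x,u,t)=(u,t,Q(x)+u(x)),\qquad t\in\C^d,$$
where $u$ ranges over a complement of $\{dQ_x:x\in\C^\kappa\}$ in $\mathrm{Hom}(\C^\kappa,\C^c)$.
The equation of $Z(F)$ is $dQ_x+u=0$. For the second kind, take $C$ general and
$$F(x,x',u,t)=(u,t,C(x)+x'\cdot x'+u(x)),\qquad x'\in\C^{n-m-3},\quad t\in\C^d.$$
Here $u$ ranges over the sum of the space of linear forms on $\C^4$ and a complement of the span of the
$\partial_iC$ among the quadratic forms. The equations of $Z(F)$ say that $x'=0$ and that the first and second
derivatives of $C+u$ vanish at $x$. In both cases the equations cut out the $t$-space transversely, and
$\lambda$ is constant on it.

Let $V_0$ be an irreducible component of $V$. Since $V$ is the degeneracy locus of a map from a bundle of
rank $d$ to one of rank $3$, the codimension of $V_0$ in $\cJ^{r+1}$ is at most $(n-d)+(d-2)=n-2$. On the
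other hand, a fibre of $\lambda:V_0\to\C^3$ consists of jets which are not transverse to the corresponding
fibre of $\lambda:Z^\circ\to\C^3$. By Lemma \ref{thom} it has codimension at least $n+1$. Hence $V_0$ has
codimension exactly $n-2$, and $\lambda$ is dominant on it. Theorem \ref{rigid} applies to $W=\overline{V_0}$.
\fin

\section{Achieving holomorphic models.} \label{models}
This Section proves Theorem \ref{flexible}.

\subsection{Limits of approximately holomorphic sections.}
Give $X$, $L$ and the hermitian metric real analytic structures. Analytic sections of analytic bundles
are $C^\infty$-dense \cite{Gr58}. So we can replace the connection by a nearby analytic one, $\omega$ by
the corresponding form, and $J$ by a nearby analytic compatible structure. An
$\epsilon/2$-holomorphic chart for the new data is $\epsilon$-holomorphic for the old data. We may therefore
assume that everything is analytic. Then $L$, its connection and the splitting
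$\Lambda^{1,0}\oplus\Lambda^{0,1}$ extend holomorphically to a complexification $X_\C$ of $X$.

For $x\in X$, identify $(T_xX,J,\omega)$ with $(\C^n,i,i\sum dz_j\wedge d\bar z_j)$. A {\it $k$-chart} at
$x$ is the map $z\mapsto\exp_x(k^{-1/2}z)$, together with a unit frame of $L^k$ parallel along the rays.
By compactness, it extends holomorphically to a chart of $X_\C$ on a ball whose radius is a uniform multiple
of $k^{1/2}$. The coordinates are $(z,\zeta)\in\C^{2n}$, and $X=\{\zeta=\bar z\}$. We trivialize
$\Lambda^{1,0}$ by the $(1,0)$-parts of the $dz_j$. As $k\to\infty$, $J$ tends to the standard structure and
the connection tends to
$$d+\tfrac12(z\cdot d\zeta-\zeta\cdot dz),$$
uniformly in $x$ and on compact subsets of $\C^{2n}$. The transitions between $k$-charts at bounded
$g_k$-distance tend to those of this flat model, with all derivatives, including those with respect to the centre.

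Let $s_k$ be asymptotically holomorphic sections of $L^k\ox\C^{m+1}$. This means that
$|\nabla^ls_k|=O(1)$ and $|\nabla^l\bar\partial s_k|=O(k^{-1/2})$ in the metric $g_k$, for all $l\geq0$.
Any sequence of $k_\nu$-charts with $k_\nu\to\infty$ has a subsequence along which the sections converge in
$C^\infty_{loc}(\C^n)$ to $h(z)e^{-|z|^2/2}$, with $h:\C^n\to\C^{m+1}$ entire. We call $h$ a {\it limit}.
The set $\cH$ of limits is compact for locally uniform convergence. Moving the centres to the point $a$
replaces $h$ by $h(a+z)e^{-\bar a\cdot z-|a|^2/2}$.

\begin{theorem}[Special case of Theorem 1.1 and Proposition 3.1 in \cite{Au01b}] \label{Auroux}
Let $\hat\cB$ be a closed algebraic set of codimension greater than $n$ in the space $\cP^r$ of $r$-jets at
$0$ of holomorphic maps $\C^n\to\C^{m+1}$. Assume that it is invariant under coordinate changes in $\C^n$ and
under multiplication by non-vanishing functions. Then, for large $k$, there are asymptotically holomorphic
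sections $s_k$ whose holomorphic jets $(s_k,\partial s_k,\ldots,(\partial^rs_k)_{\rm sym})$ stay at a uniform
positive distance from $\hat\cB$.
\end{theorem}
Auroux proves uniform transversality to a Whitney stratification, which in codimension greater than $n$ means
exactly this. Given a negligible set $\cB\subset\cJ^r$, we take for $\hat\cB$ the closure of
$$\{p:\ p(0)\neq0,\ j^r[p](0)\in\cB\}\ \cup\ \{p:\ p(0)=0,\ dp(0)\mbox{ is not onto}\}.$$
The second set has codimension $(m+1)+(n-m)=n+1$. The holomorphic jet of $s_k$ at the centre of the chart
converges to the jet of $h$ at $0$. Since the centres are arbitrary,
\begin{equation} \label{good}
\mbox{every } h\in\cH \mbox{ has } 0 \mbox{ as a regular value, and } [h] \mbox{ avoids } \cB.
\end{equation}

\subsection{An approximation result.}
The next lemma resembles the polynomial approximation in \cite{Pr00}. We use a Weierstrass
kernel, since all the variables are complexified together.
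\begin{lemma} \label{approx}
Given asymptotically holomorphic sections $s_k$, there are holomorphic sections $\tilde s_k$ on a fixed
neighborhood of $X$ in $X_\C$ with the following property. Along any sequence of charts in which $s_k$ has limit
$h$, the sections $\tilde s_k$ converge to $h(z)e^{-z\cdot\zeta/2}$ locally uniformly on $\C^{2n}$.
\end{lemma}
\noindent{\bf Proof:}
Choose a finite dimensional space of analytic sections of $L$ which generates all $2$-jets of smooth sections
at every point. From it choose, continuously in $x'\in X$, a section of $L\ox L_{x'}^*$ whose $2$-jet in the
$1$-chart at $x'$ is $1-|z|^2/2$. Multiply it by $\exp(-A|\iota(x)-\iota(x')|^4)$, where $\iota$ is an analytic
embedding of $X$ in a Euclidean space and $A$ is large. The resulting kernel $\Pi(x,x')$ extends holomorphically
in $x$ to a fixed neighborhood of $X$, with uniform bounds. Writing $\delta=d_g(x,x')$, we have on $X\times X$
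$$|\Pi(x,x')|\leq1-c\delta^2,\qquad|\nabla_x\Pi(x,x')|\leq C\delta,$$
for some constants $c,C>0$. Define
$$\tilde s_k(\xi)=\Big(\frac k{2\pi}\Big)^n\int_X\Pi(\xi,x')^{k}s_k(x')\,\frac{\omega^n}{n!}(x').$$
In the complexified $1$-chart at $x$, Taylor's formula gives
$$|\Pi(\xi,x')|\leq1-c\delta^2+C'\delta|\xi|+C'|\xi|^2\leq1-\tfrac c2\delta^2+C''|\xi|^2.$$
So on the ball of radius $R$ of the $k$-chart at $x$ we have
$|\Pi|^k\leq\exp(C''R^2-\frac c2k\delta^2)$. It follows that $\tilde s_k$ is bounded on that ball,
independently of $x$ and of large $k$.

Let $x'$ have coordinate $w$ in the $k$-chart at $x$. Up to $O(\delta^3)$, $\Pi(x,x')$ is $1-|w|^2/2k$ times
parallel transport along the geodesic. Hence $\Pi(x,x')^k\to e^{-|w|^2/2}$. Along a sequence with limit $h$,
dominated convergence and the mean value property give
$$\tilde s_k(x)\longrightarrow\pi^{-n}\int_{\C^n}h(w)e^{-|w|^2}\,d\mathrm{vol}(w)=h(0).$$
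As the sequence is arbitrary, $\sup_X|\tilde s_k-s_k|\to0$. The claimed convergence thus holds on
$\{\zeta=\bar z\}$. This is a set of uniqueness for holomorphic functions, so Montel's theorem extends the
convergence to $\C^{2n}$.
\fin

\subsection{The local result.}
We now show that an error which depends on the point only through its image is harmless at a stable singularity.
\begin{proposition} \label{local}
Let $F$ be holomorphic near $z_0\in\C^n$ and stable at $z_0$. Let $p$ be a smooth map from a neighborhood of
$F(z_0)$ to $\C^N$. Let $\Phi_\nu(z,p)$ be holomorphic on a fixed neighborhood of $(z_0,p(F(z_0)))$ and converge
uniformly to $F(z)$. Suppose that smooth maps $f_\nu$ converge to $F$ in $C^1$ near $z_0$ and satisfy
\begin{equation} \label{implicit}
f_\nu(z)=\Phi_\nu\big(z,p(f_\nu(z))\big).
\end{equation}
Let $z_\nu\to z_0$, $w_\nu=f_\nu(z_\nu)$ and $F_\nu=\Phi_\nu(\cdot,p(w_\nu))$. Then for large $\nu$ there are
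germs of diffeomorphisms $\phi_\nu$ and $\psi_\nu$, fixing $z_\nu$ and $w_\nu$, such that
$$\psi_\nu\circ f_\nu=F_\nu\circ\phi_\nu,\qquad d\phi_\nu(z_\nu)\to\mathrm{Id},\qquad d\psi_\nu(w_\nu)\to\mathrm{Id}.$$
\end{proposition}
\noindent{\bf Proof:}
For large $\nu$ the germ of $F_\nu$ at $z_\nu$ is stable, since $\cU$ is closed. Let $\dot\Phi_l$ be the derivative
of $\Phi_\nu$ with respect to $p_l$ at $p(w_\nu)$. It tends to zero with all its derivatives. We first solve
\begin{equation} \label{linear}
\dot\Phi_l=dF_\nu\cdot\xi_l-\upsilon_l\circ F_\nu,\qquad\xi_l(z_\nu)\to0,\quad\upsilon_l(w_\nu)\to0.
\end{equation}
Consider the linear map
$$(\xi,M,v)\mapsto dF_\nu\cdot\xi+M\cdot(F_\nu-w_\nu)-v\ \in\ \cO^m/\fm^{m+1}\cO^m.$$
Here the vector $\xi$ and the matrix $M$ are polynomials of degree at most $m$ in $z-z_\nu$, and $v$ is constant.
These maps act between fixed finite dimensional spaces and converge to a surjective map. So they have bounded right
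inverses. This solves (\ref{linear}) up to a remainder in $(\fm^{m+1}+\fm_{F_\nu})\cO^m$. Since $\fm^mT^1=0$,
$$\fm^{m+1}\cO^m\subset dF_\nu\cdot\fm\cO^n+\fm_{F_\nu}\cO^m.$$
Multiplying (S1) by the components of $F_\nu-w_\nu$ shows that every element of $\fm_{F_\nu}\cO^m$ has the form
$dF_\nu\cdot\xi-\upsilon\circ F_\nu$ with $\xi(z_\nu)=0$ and $\upsilon(w_\nu)=0$. So the remainder can be absorbed
without changing the values at the base points. This proves (\ref{linear}).

Take $\alpha_p$, $\beta_p$ as in (S2) for $\Phi_\nu$. Their derivatives in $p_l$ at $p(w_\nu)$ also solve the
equation in (\ref{linear}). They differ from $(\xi_l,\upsilon_l)$ by a pair of $F_\nu$-related vector fields,
whose flows are intertwined by $F_\nu$. Compose $\alpha_p$ and $\beta_p$ with these flows at the complex times
$p_l-p_l(w_\nu)$. The identity in (S2) is preserved, and the derivatives become $(\xi_l,\upsilon_l)$. Put
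$$\phi_\nu(z)=\alpha_{p(f_\nu(z))}(z),\qquad\psi_\nu(w)=\beta_{p(w)}(w).$$
Then (\ref{implicit}) and (S2) give $\psi_\nu\circ f_\nu=F_\nu\circ\phi_\nu$. By (\ref{linear}), the differentials
at the base points tend to the identity.
\fin

\subsection{The global construction.}
It remains to perturb the linear system so that an equation of the form (\ref{implicit}) holds near all its
critical points.

\medskip
\noindent{\bf Proof of Theorem \ref{flexible}:}
Let $\cU^\circ$ be the set of smooth points of $\cU$ at which its codimension is exactly $n$. Enlarge $\cB$ by
$\cU-\cU^\circ$ and, if $\cU^\circ\neq\emptyset$, by the negligible set which Lemma \ref{thom} associates to
$\cU^\circ$. Choose sections satisfying (\ref{good}) and replace them by those of Lemma \ref{approx}, which we
again call $s_k$. For $h\in\cH$, every unstable point of $[h]$ is now a transverse, hence isolated, intersection of
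$j^{m+1}[h]$ with $\cU^\circ$. By compactness there is $\eta>0$ such that $dh(0)$ is onto whenever $h\in\cH$ and
$|h(0)|\leq4\eta$. The set $\cH_0$ of limits for which $0$ is an unstable point of $[h]$ is compact.

\smallskip
{\it Step 1: the unstable points.}
For $x\in X$ put $h_x(z)=s_k(z,0)$, in a $k$-chart at $x$. This map is holomorphic, and it converges to $h$ along
any sequence with limit $h$. Let $T_k$ be the set of points $x$ such that $h_x(0)\neq0$ and $[h_x]$ is unstable at $0$.

Along a sequence of charts with limit $h$, the map $x\mapsto j^{m+1}[h_x](0)$ converges in $C^1_{loc}$ to
$j^{m+1}[h]$ on $\{h\neq0\}$. No point of $T_k$ approaches a zero of $h$, because $dh$ is onto there. A transverse
intersection persists, and stays locally unique, under $C^1$-small perturbations. So the limit belongs to $\cH_0$ if
and only if the $g_k$-distance from the centres to $T_k$ tends to $0$. Moreover, the $g_k$-distance between distinct
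points of $T_k$ cannot tend to $0$. Hence there is $\rho>0$ such that, for large $k$, the balls $\{|z|\leq3\rho\}$ of
the $k$-charts at the points of $T_k$ are disjoint.

Consider cut-off functions $\chi(z,y)=\chi'(z)\chi''(y)$ on $\C^n\times Y$, with $\chi'$ supported in
$\{|z|\leq2\rho\}$. Say that $\chi$ {\it suits} $h\in\cH_0$ if:
\begin{enumerate}
\item $\chi=1$ near $(0,[h(0)])$, and $h$ has no zero on the support of $\chi'$;
\item no critical point of $[h]$ in the support of $d\chi'$ is mapped to the support of $\chi''$.
\end{enumerate}
Every $h\in\cH_0$ has such a function. Indeed, $0$ is isolated among the critical points of its fibre, since
otherwise there would be a curve of unstable points. So it is enough to take first $\chi'$ and then $\chi''$ with
small support.

Both conditions are open in $h$. We can therefore write $\cH_0$ as a finite union of compact sets $\cH_0^i$, with one
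function $\chi_i$ suiting all of $\cH_0^i$. Fix a $k$-chart at each $x\in T_k$. Let $\chi_x$ be the function $\chi_i$
for which $\cH_0^i$ is nearest to $h_x$, in the supremum norm on the unit ball. A limit along points of $T_k$ with
constant index $i$ then lies in $\cH_0^i$.

\smallskip
{\it Step 2: equations for the fibres.}
For $\xi\in X_\C$ and $y\in Y$ put
$$G_k(\xi,y)=\big((1-P_y)s_k(\xi),\ P_y\,\partial s_k(\xi)\big).$$
This is a section of $L^k\ox(y^\perp\oplus(y\ox\Lambda^{1,0}))$, a bundle of rank $m+n$, and it is holomorphic in
$\xi$. Along a sequence with limit $h$ it converges to
$$G_h(z,\zeta,y)=e^{-z\cdot\zeta/2}\big((1-P_y)h(z),\ P_y(dh(z)-h(z)\,\zeta\cdot dz)\big).$$
If $h(z)\neq0$, then $G_h(z,\cdot,\cdot)$ has exactly one zero, namely
\begin{equation} \label{zero}
y=[h(z)],\qquad\zeta=\zeta_h(z):=\partial_z\log|h(z)|^2.
\end{equation}
This zero is non-degenerate: the first equation determines $y$ transversely, and the second is then an invertible
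affine equation for $\zeta$.

As real bundles, $TX_\C|_X=TX\ox\C=TX\oplus T^{0,1}X$. Choose a smooth tubular neighborhood of $X$ with normal bundle
$T^{0,1}X$, and call its projection $\pi$. In $k$-charts, $\pi$ converges with all derivatives to
$(z,\zeta)\mapsto z$. Fix
$$R>\sup\{|\zeta_h(0)|:h\in\cH,\ |h(0)|\geq\eta\}.$$
Let $D_k(x)\subset\pi^{-1}(x)$ be the closed normal disc of radius $Rk^{-1/2}$, normalized so that in the $k$-chart at
$x$ it converges to $\{z=0,\ |\zeta|\leq R\}$. For $\xi$ in the union of these discs define
$$G_k'(\xi,y)=G_k(\xi,y)+\sum_{x\in T_k}\chi_x(\pi(\xi),y)\,\big(G_{h_x}-G_k\big)(\xi,y),$$
where each term is computed in the chart at $x$. The terms have disjoint supports and tend uniformly to zero with all
derivatives. So $G_k'$ has the same limits as $G_k$.

\smallskip
{\it Step 3: the new linear system.}
For large $k$, and every $x$ with $|s_k(x)|\geq\eta$, the section $G_k'$ has exactly one zero $(\gamma_k(x),f_k(x))$ in
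$D_k(x)\times Y$, and this zero is interior and non-degenerate. Otherwise a sequence of exceptions would have a limit
contradicting (\ref{zero}). By the implicit function theorem, $\gamma_k$ and $f_k$ are smooth on $\{|s_k|>\eta\}$.
Along a sequence with limit $h$ they converge there, with all derivatives, to $(z,\zeta_h(z))$ and $[h(z)]$.

Let $\beta:\R\to[0,1]$ be smooth, equal to $0$ up to $2\eta$ and equal to $1$ from $3\eta$ on. Put
$$\sigma_k=s_k+\beta(|s_k|)\,(P_{f_k}s_k-s_k).$$
These smooth sections on $X$ have the same limits as $s_k$, and $[\sigma_k]=f_k$ where $|s_k|\geq3\eta$.

\smallskip
{\it Step 4: the models.}
We claim that, for large $k$, $\sigma_k$ has $\epsilon$-holomorphic models avoiding $\cB$. If not, there are
$k_\nu\to\infty$ and points $x_\nu$ at which no such model exists. Pass to a subsequence with limit $h$. Since charts
can be shrunk, it suffices to check $\epsilon$-holomorphicity and the avoidance of $\cB$ at $x_\nu$ and its image.

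Suppose that $h(0)=0$. Then $dh(0)$ is onto. Complete the components of $e^{|z|^2/2}\sigma_k$ to a chart by means of
linear functions of $z$. These charts converge in $C^1$ to a biholomorphism, so they are eventually
$\epsilon$-holomorphic. They give the model at the base locus, and away from it they make $[\sigma_k]$ a holomorphic
submersion. If $h(0)\neq0$ and $0$ is a regular point of $[h]$, argue in the same way with the components of
$[\sigma_k]$ in an affine chart of $Y$. Both cases contradict the choice of $x_\nu$.

So $0$ is a critical point of $[h]$. Then $|h(0)|>4\eta$, and $[\sigma_k]=f_k$ on a ball of fixed $g_k$-radius around
$x_\nu$. After passing to a subsequence, we are in one of two situations. Either $x_\nu$ lies in none of the balls
$\{|z|\leq3\rho\}$ of Step 1, and $G_k'=G_k$ over a ball of fixed $g_k$-radius around it. Or it lies in the ball centred
at a point $c_\nu\in T_{k_\nu}$, and the cut-off function $\chi$ of $c_\nu$ does not depend on $\nu$. In the second
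situation we switch to the charts at $c_\nu$, and call $h$ the limit in these charts. In both, $x_\nu$ converges to a
critical point $z_0$ of $[h]$.

In the second situation $\chi$ suits $h$. So near $(z_0,[h(z_0)])$ it is a function $t(y)$ of $y$ alone, and
$$G_k'=(1-t(y))\,G_k+t(y)\,G_{h_{c_\nu}}.$$
In the first situation put $t=0$ and omit the second term.

Choose a unitary basis of $\C^{m+1}$ with $[h(z_0)]=[1:0]$. Write $y=[1:w]$ and $[h]=[1:F]$. Then
$$P_y=(1+\bar w\cdot w)^{-1}\,(1,w)^T(1,\bar w).$$
Replace $\bar w$ by an independent complex variable $v$, and $t(y)$ by an independent complex variable $t$. The matrix
$P$ remains a projection of rank one with image $[1:w]$. The equation $G_k'=0$ becomes a system of $m+n$ holomorphic
equations in $(z,\zeta,w,v,t)$, on a fixed neighborhood of the limit point. The limit system is equivalent to
$$w=F(z),\qquad\zeta=\partial_z\log\big((1,v)\cdot h(z)\big),$$
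and it is non-degenerate in $(w,\zeta)$. So for large $\nu$ the system can be solved for $(w,\zeta)$. We get
$w=\Phi_\nu(z,v,t)$, with $\Phi_\nu$ holomorphic and converging to $F(z)$.

Now use $z\circ\gamma_k$ as a chart of $X$. It converges to the identity with all derivatives. In this chart $f_k$
satisfies (\ref{implicit}), with $p(w)=(\bar w,t(w))$. If $F$ is stable at $z_0$, Proposition \ref{local} gives charts,
eventually $\epsilon$-holomorphic, in which $f_k$ equals $F_\nu$. If $F$ is unstable at $z_0$, Step 1 shows that we
are in the second situation and that $z_0=0$. Then $t=1$, so $G_k'=G_{h_{c_\nu}}$. By (\ref{zero}), $f_k$ equals the
holomorphic map $[h_{c_\nu}]$ in the chart $z\circ\gamma_k$.

In both cases the models converge to $F$. By (\ref{good}), their jets at $x_\nu$ eventually lie outside the closed set
$\cB$. This contradicts the choice of $x_\nu$.
\fin

\begin{remark}
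The difference between $\sigma_k$ and the sections of Theorem \ref{Auroux} tends to zero in every $C^l$-norm of $g_k$.
So the models are obtained by a small perturbation of an asymptotically holomorphic linear system, as envisaged
in \cite{Au01a}.
\end{remark}

\section{Topological obstructions.} \label{topol}
This Section proves Lemma \ref{thom} and Theorem \ref{rigid}. No asymptotic estimate is used.

\subsection{The singular loci are not empty.} \label{nonempty}
\begin{proposition} \label{meets}
Given $n$, $m$ and $r$, there is $\epsilon\in(0,1)$ with the following property. Suppose that $(TX,J)$ is trivial, that
$k\geq1$, and that a section $s$ of $L^k\ox\C^{m+1}$ has $\epsilon$-holomorphic models. Then $W([s])\neq\emptyset$ for
every proper closed invariant algebraic set $W\subset\cJ^r$ of codimension at most $n$. For $r=1$, models in tame charts
of class $C^1$ suffice.
\end{proposition}
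\noindent{\bf Proof:}
We may assume that $W$ is irreducible. Put $f=[s]$. Cover $X$ by finitely many open sets $U_a$, each inside one of the
charts of Definition \ref{def_models}, so that no point lies in more than $2n+1$ of them. Let $\rho_a$ be a subordinate
partition of unity. Near $B$ we use only the charts of the first kind. With these, the chart of the target at $y$ is
the holomorphic affine chart $T_yY=\mathrm{Hom}(y,y^\perp)\to Y$. The charts give complex structures $J_a$ on $TX$ and
$I_a$ on $f^*TY$ with $df\circ J_a=I_a\circ df$. Our aim is to assemble the jets of the models into a continuous section.

\smallskip
{\it Step 1: first order.}
Put $A=\sum\rho_aJ_a$ and $A'=\sum\rho_aI_a$. By tameness they have no real eigenvalue. Apply to them, by functional
calculus, the function equal to $i$ on the upper half plane and to $-i$ on the lower one. We obtain continuous complex
structures $J'$ on $TX$ and $I'$ on $f^*TY$. Since $df$ intertwines $A$ and $A'$, it intertwines $J'$ and $I'$.
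Near $B$ we have $I'=I$, and along $B$ the surjective map $\nabla s$ is $J'$-linear.

The same construction, applied to the segments from $A$ to $J$ and from $A'$ to $I$, gives homotopies of complex
structures. Hence $(TX,J')$ is trivial, and $(f^*TY,I')$ is isomorphic to $(f^*TY,I)$ by a map which is the identity
near $B$.

\smallskip
{\it Step 2: higher order.}
We construct, continuously in $x\in X-B$, a holomorphic $r$-jet
$$\Theta(x):(T_xX,J')\to(T_{f(x)}Y,I')$$
which has linear part $df_x$ and lies in the orbit of the jets of the models at $x$. For $r=1$ take $\Theta=df$.

In general, the Taylor polynomial of the model $F_a$ is a jet from $(T_xX,J_a)$ to $(T_{f(x)}Y,I_a)$. Transport it by the
complex linear isomorphisms $\frac12(1-J'J_a)$ and $\frac12(1-I'I_a)$. These intertwine $df$, so the result
$\Theta_a(x)$ has linear part $df_x$. Formula (\ref{holpart}) gives pairs $g_{ab}(x)$ of jets of coordinate changes,
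continuous on $(U_a\cap U_b)-B$, with
$$g_{ab}\Theta_b=\Theta_a.$$
Their linear parts fix $df_x$ and lie within $O(\epsilon)$ of the identity. They need not form a cocycle.

Let $g$ be a pair of jets of coordinate changes whose linear part is close to the identity. It acts on the truncated
polynomial algebras of source and target with eigenvalues close to $1$. So the principal powers $g^t$, $0\leq t\leq1$,
are defined and depend continuously on $(g,t)$. They are algebra automorphisms, because multiplication intertwines
$g\ox g$ with $g$, and $(g\ox g)^t=g^t\ox g^t$. If $g$ fixes a jet, then pull-back by that jet intertwines the two actions
of $g$, so $g^t$ fixes the jet as well.

Call a {\it solution} at $x$ a family $(\gamma_b)$ of such pairs, indexed by the $b$ with $x\in U_b$, such that the linear
parts fix $df_x$ and $\Theta=\gamma_b\Theta_b$ does not depend on $b$. On $U_a$ we have the solution $(g_{ab})_b$.
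Given another solution $(\gamma_b)$, put $u_b=g_{ab}\gamma_b^{-1}$. Each $u_b$ sends $\Theta$ to $\Theta_a$, so
$u_a^{-1}u_b$ fixes $\Theta$. Therefore
\begin{equation} \label{path}
\gamma_b(t)=u_a^t\,(u_a^{-1}u_b)^t\,\gamma_b
\end{equation}
is a path of solutions from $(\gamma_b)$ to $(g_{ab})$, with common value $u_a^t\Theta$.

We now define a continuous solution on $\{\rho_1+\cdots+\rho_a>0\}-B$ by induction on $a$. Put
$$t=\min\big(1,\ 2\rho_a/(\rho_1+\cdots+\rho_a)\big).$$
Keep the previous solution where $t=0$, take $(g_{ab})$ where $t=1$, and use (\ref{path}) in between. At a given point,
at most $2n+1$ steps change anything. So all linear parts stay within $O(\epsilon)$ of the identity, with a constant
depending only on the dimensions. For $\epsilon$ small in terms of $n$, $m$ and $r$, all the powers are defined.
The final solution gives $\Theta$.

\smallskip
{\it Step 3: a degree argument.}
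Suppose that $W(f)=\emptyset$. Then $\Theta(x)\notin W$ for all $x$. Near $B$ the map $df$ is onto, so we may cut off the
non-linear terms of $\Theta$ there without losing this property. By Step 1 we regard $\Theta(x)$ as a polynomial map
$\C^n\to\mathrm{Hom}(y,y^\perp)$, where $y=f(x)$. Let $\partial's$ be the $J'$-linear part of $\nabla s$. Let $\beta$ be
a cut-off function equal to $1$ near $B$ and supported in a sufficiently small neighborhood of $B$. Put
$$\hat\Theta(x)(z)=s(x)+\Theta(x)(z)\,s(x)+\beta(x)\,P_y\,\partial's(x)(z).$$
Near $B$ this equals $s+\partial's$. So it extends to a continuous section of $L^k\ox\cP^r$ over $X$.

Let $\hat W\subset\cP^r$ be the closure of $\{p:p(0)\neq0,\ j^r[p](0)\in W\}$. It is an algebraic cone of codimension
$q\leq n$. For $p\in\hat W$, the vector $p(0)$ and the image of $dp(0)$ do not span $\C^{m+1}$. For $p=\hat\Theta(x)$ with
$\beta(x)\neq0$, they do. Where $\beta=0$, the projectivization of $\hat\Theta(x)$ is $\Theta(x)$. So $\hat\Theta$ never
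meets $\hat W$.

We obtain a map $X\to\mathbb{P}(\cP^r)$ which pulls $\cO(1)$ back to $L^k$ and misses a subvariety of codimension $q$.
The dual class of that subvariety is a positive multiple of the $q$-th power of the hyperplane class. Hence
$[\omega]^q=0$, which is impossible for $q\leq n$.
\fin

\noindent{\bf Proof of Lemma \ref{thom}:}
Take the canonical Whitney stratification of $\overline Z$ in which $Z$ is a union of strata. Its strata are algebraic and
invariant. Let $N\subset\cJ^{r+1}$ be the set of jets which meet some stratum non-transversely. It is constructible and
invariant, and it is closed by Whitney's condition (a). So it is algebraic.

Let $X$ be an abelian variety of dimension $n$, with an ample line bundle $L$ whose sections generate $r$-jets. By
Sard's theorem, a general holomorphic section $s$ of $L\ox\C^{m+1}$ is transverse to zero, and $j^r[s]$ is transverse to
all the strata. Thus $N([s])=\emptyset$, and Proposition \ref{meets} shows that $N$ has codimension greater than $n$.
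If $Z$ has codimension $n$, the same Proposition shows that $j^r[s]$ meets $\overline Z$. By transversality it misses
$\overline Z-Z$, so it meets $Z$ transversely.
\fin

\subsection{Symplectic manifolds with no algebraic surfaces.}
Let $\fg$ be the nilpotent Lie algebra with basis $E_1,\ldots,E_{2n}$ and brackets $[E_i,E_j]=(j-i)E_{i+j}$, where
$E_l=0$ for $l>2n$. Its structure constants are rational, so it defines a compact nilmanifold $X$ (cf.\ \cite{BT00}).
Let $\theta_i$ be the dual invariant forms and put
$$q_l=\sum_{1\leq i<j\leq2n,\ i+j=l}(j-i)\,\theta_i\wedge\theta_j.$$
Then $d\theta_l=-q_l$ for $l\leq2n$. The form $q_{2n+1}$ is closed, because it equals $-d\theta_{2n+1}$ in the analogous
algebra of dimension $2n+1$. It pairs $E_i$ with $E_{2n+1-i}$, so it is non-degenerate, and its class is rational.
Let $\omega$ be a positive multiple of it which is of integer class. An invariant frame trivializes $TX$ as a symplectic
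bundle, so $(TX,J)$ is trivial for every compatible $J$.

\begin{lemma} \label{nil}
If $S$ is a compact connected K\"ahler manifold and $\varphi:S\to X$ is continuous, then $\varphi^*[\omega]^2=0$.
\end{lemma}
\noindent{\bf Proof:}
With $\theta(t)=\sum\theta_it^i$ we have $\sum q_lt^l=\theta(t)\wedge t\theta'(t)$. This form is decomposable, so its
square vanishes. The coefficient of $t^{4n+2}$ gives
\begin{equation} \label{ideal}
q_{2n+1}^2=2\sum_{l\leq2n}d\theta_l\wedge q_{4n+2-l}.
\end{equation}
We may take $\varphi$ smooth. The de Rham algebra of $S$ is formal \cite{DGMS75}, and $\Lambda\fg^*$ is a minimal algebra.
By the lifting property of minimal algebras, there is a morphism of differential algebras
$\Lambda\fg^*\to(H^*(S;\R),0)$ which induces $\varphi^*$ in cohomology. It kills every $d\theta_l$. By (\ref{ideal}) it
kills $\omega^2$.
\fin

\subsection{Proof of Theorem \ref{rigid}.}
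We first define $\cB$. Let $W^\circ\subset W$ be the invariant dense open set where $W$ is smooth and
$\lambda=(\lambda_1,\lambda_2)$ is a regular submersion. The fibres of $\lambda$ in $W^\circ$ are smooth invariant
varieties of codimension $n$. The preimage of $W$ in $\cJ^{r+1}$ is irreducible. In it, the jets which meet one of these
fibres transversely form an invariant Zariski open set, which is not empty by Lemma \ref{thom}(2). Its complement $W'$
therefore has codimension at least $n-1$ in $\cJ^{r+1}$. Divide $W'$ into finitely many smooth invariant pieces. Let $\cB$
be the union of the negligible sets which Lemma \ref{thom}(1) associates to them.

Let $F$ be a holomorphic map avoiding $\cB$. Then $W'(F)$ has dimension at most $1$. The set $W(F)-W'(F)$ is a smooth
surface, on which $\lambda\circ j^rF$ is a local biholomorphism to $\C^2$. Every irreducible component of $W(F)$ has
dimension at least $2$, because $W$ has codimension $n-2$ in a smooth variety. Hence $W(F)$ has pure dimension $2$, and
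$\lambda$ gives local coordinates on a dense open subset of it.

Now let $X$ be the nilmanifold above and take $\epsilon$ as in Proposition \ref{meets}. Suppose that $s$ has
$\epsilon$-holomorphic models $F_a$ avoiding $\cB$, in charts $\phi_a$, and put $f=[s]$. The set $W(f)$ is compact, and by
Proposition \ref{meets} it is not empty.

By Lemma \ref{invariance}, a transition $\phi_a\circ\phi_b^{-1}$ restricts to a homeomorphism between open subsets of
$W(F_b)$ and $W(F_a)$ which preserves $\lambda$. This homeomorphism is holomorphic on the dense open set where $\lambda$
gives coordinates on both sides. Since the transition is $C^1$, the Cauchy--Riemann equations hold on the whole regular
part of $W(F_b)$. By the Riemann extension theorem, the homeomorphism lifts to a unique biholomorphism between the
normalizations. By uniqueness, these lifts form a cocycle.

The normalizations thus glue to a normal complex surface with a finite proper map onto $W(f)$. This surface is compact.
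On each of its components, $\lambda_1$ and $\lambda_2$ are meromorphic functions with $d\lambda_1\wedge d\lambda_2\neq0$.
Let $S$ be a resolution of one component. It is a smooth compact surface of algebraic dimension $2$, so it is projective
by the theorem of Chow and Kodaira (see \cite[Chapter IV]{BHPV04}).

The natural map $\varphi:S\to X$ is holomorphic in each chart $\phi_a$, and it is an immersion on a dense open set.
Since $\omega$ tames the charts, its restriction to a complex $2$-plane of a chart satisfies
$$\omega^2=(\omega^{1,1})^2+2\,\omega^{2,0}\wedge\omega^{0,2}>0.$$
Therefore $\int_S\varphi^*\omega^2>0$. This contradicts Lemma \ref{nil}.

For the last statement of the Theorem, $W$ is pulled back from $\cJ^1$. So $W(f)$ is well defined for tame $C^1$ charts,
and it is not empty by the case $r=1$ of Proposition \ref{meets}. The transitions preserve $\lambda$ on a dense open set,
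by the second part of Lemma \ref{invariance}. The rest of the argument used only that the charts are tame and of
class $C^1$.
\fin

\begin{remark}
Theorem \ref{main_thm} leaves open the value $m=12$ for large $n$, as well as some pairs with $n<18$. For $m=12$ the
cubic surface singularities appear along a curve. The unstable points are then not isolated, and this stratum is too small
to give a surface. Also, Theorem \ref{rigid} concerns generic models, as the conjecture does. It does not exclude maps
whose holomorphic models meet $\cB$.
\end{remark}

\end{document}
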